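\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\del{\partial}
\newcommand\LL{\mathcal{L}}
\newcommand{\defin}[1]{\textbf{#1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title{The topology of Liouville domains in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact almost complex manifold of dimension at least eight is a Liouville domain whenever its boundary is non-empty, connected and carries the fundamental group. This settles the existence problem for Liouville structures on simply connected manifolds with connected boundary in these dimensions.

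For an arbitrary compact connected almost complex manifold of dimension $2n\geq 6$ with non-empty boundary, we prove existence after connected sum with copies of $S^n\times S^n$. Both results extend to cobordisms with any prescribed contact structure on the concave end.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

A basic existence problem in symplectic topology asks which compact manifolds are \emph{Liouville domains}. A Liouville domain is a compact manifold $W^{2n}$ with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the vector field $Z$ defined by $\iota_Zd\lambda=\lambda$ points outwards along $\del W$. The boundary then inherits a contact structure, which is called \emph{exactly fillable}. Evidently $W$ must be almost complex and have non-empty boundary. For the smaller class of Stein domains there is one further condition, and the answer is complete.

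\begin{Theorem}[\cite{Eli90,CE}]\label{thm:stein}
A compact almost complex manifold of dimension $2n\geq 6$ is a Stein domain, in the given homotopy class, if and only if it can be built from handles of index at most $n$. \qed
\end{Theorem}

Bowden, Crowley and Stipsicz \cite{BCS1,BCS2} combined this theorem with surgery theory to determine which almost contact manifolds are Stein fillable. All the obstructions they found come from the bound on the indices.

Liouville domains need not obey this bound. McDuff \cite{McD} found examples with disconnected boundary, and further ones are due to Geiges \cite{Gei}, Mitsumatsu \cite{Mit} and, in all dimensions, Massot--Niederkr\"uger--Wendl \cite{MNW}. These come from Anosov flows or lattices in Lie groups. Other examples have been obtained from products, handle attachments and hyperbolic dynamics \cite{EG,Avd,Hua,BCS1,BGMZ}. On the flexible side, Eliashberg and Murphy \cite{EM} proved an existence theorem for Liouville \emph{cobordisms} of arbitrary topology. It requires an overtwisted concave end, and such an end can never be filled.

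Our main result is that for Liouville domains the bound $n$ in Theorem~\ref{thm:stein} can be raised to $2n-2$.

\begin{Theorem}\label{thm:main}
Let $(W,J)$ be a compact connected almost complex manifold of dimension $2n\geq 8$. Suppose that $\del W$ is non-empty and connected and that $\pi_1(\del W)\to\pi_1(W)$ is onto. Then $W$ admits the structure of a Liouville domain whose compatible almost complex structures are homotopic to $J$.
\end{Theorem}

\begin{Corollary}\label{cor:simply}
A compact simply connected manifold of dimension $2n\geq 8$ with non-empty connected boundary is a Liouville domain if and only if it is almost complex. \qed
\end{Corollary}

For example, the complement of a ball in $\mathbb{CP}^n$ is a Liouville domain for $n\geq 4$. By Theorem~\ref{thm:main}, so is every oriented $2$-disc bundle over a closed almost complex manifold of dimension at least six.

If we allow stabilization by $S^n\times S^n$, as is customary in modified surgery, then no condition remains beyond the evident ones.

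\begin{Theorem}\label{thm:stable}
Let $W$ be a compact connected stably complex manifold of dimension $2n\geq 6$ with non-empty boundary. Then for some $r\geq 0$ the manifold $W\# r(S^n\times S^n)$ admits the structure of a Liouville domain inducing the given stable complex structure.
\end{Theorem}

Both theorems hold for cobordisms with an \emph{arbitrary} contact structure on the concave end; see Theorems~\ref{thm:stable-rel} and~\ref{thm:main-rel}. Passing to boundaries gives the following.

\begin{Corollary}\label{cor:fill}
Let $(M_1,\varphi_1),\dots,(M_l,\varphi_l)$ be closed connected almost contact manifolds of the same dimension, at least five. Then there are contact structures $\xi_i$ homotopic to $\varphi_i$ such that $\bigsqcup_i(M_i,\xi_i)$ is the boundary of a connected Liouville domain.
\end{Corollary}

In particular the exotic stable almost contact structures on $S^{8k-1}$, which are not Stein fillable for $k\geq 2$, are exactly fillable. This answers a question in \cite[Section~5]{BCS2}.

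\begin{Remark}
Both theorems fail in dimension four, where a Liouville domain having $S^3$ as a boundary component is a ball (see \cite{McD,CE}). We do not know whether one can always take $r=0$ in Theorem~\ref{thm:stable}. The cases left open are handles of index $2n-1$, and handles of index $4$ in dimension six.
\end{Remark}

{\bf Outline of the paper:} In Section~\ref{sec:handles} we attach handles of index at most $2n-3$, by placing an Eliashberg--Murphy cobordism along a contact submanifold of codimension two. The two remaining indices need different ideas. In Section~\ref{sec:divisors} we construct a symplectic divisor which contains a page of an overtwisted concave end. This uses the methods of Donaldson, Giroux--Mohsen and Presas \cite{Don,Gir,Moh,Pre}. In Section~\ref{sec:stable} we add genus to the normal discs of the divisor, as in a spinal open book \cite{LVW}, and use it to absorb the monodromy of that end, which can then be filled. A twisting borrowed from knot surgery \cite{FS} confines the new homology to the middle dimension, and Theorem~\ref{thm:stable} follows. In Section~\ref{sec:codim2} we apply this result in dimension $2n-2$ to construct handles of index $2n-2$ in dimension $2n$ without stabilization, and prove Theorem~\ref{thm:main}.

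\section{Liouville cobordisms and handles}\label{sec:handles}

\subsection{Conventions and known results}
Throughout, $n\geq 3$, $I=[0,1]$ and $\lambda_0=\frac12(x\,dy-y\,dx)$. Let $N$ be a compact oriented $(2n-1)$-manifold, possibly empty or with boundary. A \emph{cobordism from $N$} is a compact manifold $W$ with
\[ \del W=-N\cup(\del N\times I)\cup\del_+W. \]
A \emph{Liouville structure} on $W$ is a form $\lambda$ such that $\omega=d\lambda$ is symplectic and $Z$ points inwards along $N$, points outwards along $\del_+W$ and is tangent to the intervals of $\del N\times I$.

Tilting the side $\del N\times I$ until $Z$ points outwards along it gives the equivalent notion of a sutured Liouville cobordism; see \cite[Section~2]{EM}. We use the sutured form when taking products, and we round corners without comment. A Liouville cobordism from $N$ can be attached to another one along any contact embedding of $N$ into the interior of the positive boundary, after rescaling and inserting a piece of symplectization.

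\begin{Definition}
Let $(N,\xi)$ be contact, and let $W$ be a cobordism from $N$ with a stable complex structure $\zeta$ extending that of $\xi$. We say that $(W,\zeta)$ \defin{is Liouville} if $W$ has a Liouville structure which induces $\xi$ on $N$ and whose stable complex structure is homotopic to $\zeta$ relative to $N$.
\end{Definition}

The map $SO(2n)/U(n)\to SO/U$ is $(2n-1)$-connected. So if $W$ is built on $N$ from handles of index at most $2n-1$, then $\zeta$ comes from an almost complex structure extending $\xi$. If the indices are at most $2n-2$, this structure is unique up to homotopy relative to $N$. A summand $S^n\times S^n$ always carries the structure induced by the standard framing of $S^n\times D^{n+1}\subset\R^{2n+1}$.

We use four $h$-principles.

\begin{Theorem}[\cite{Eli90,CE}]\label{thm:E}
The trace of a stably complex handle of index at most $n$, attached to a contact $(2n-1)$-manifold, is Liouville. \qed
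\end{Theorem}

\begin{Theorem}[\cite{BEM}]\label{thm:BEM}
An almost contact structure which is contact near a closed set $C$ is homotopic relative to $C$ to a contact structure which is overtwisted on each component of the complement of $C$. Any homotopy of almost contact structures relative to $C$ between two such contact structures can be deformed, with fixed ends, to a homotopy of contact structures. \qed
\end{Theorem}

\begin{Theorem}[{\cite[Theorem~1.1]{EM}}]\label{thm:EM}
A connected almost complex cobordism of dimension at least six between non-empty closed contact manifolds, with overtwisted negative end, admits a Liouville structure in the given homotopy class relative to the boundary. \qed
\end{Theorem}

\begin{Theorem}[{\cite{CPP}}]\label{thm:CPP}
A formal isocontact embedding of codimension two into a contact manifold of dimension at least five is homotopic, through formal isocontact embeddings, to an isocontact embedding. \qed
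\end{Theorem}

We also use Wall's theorem \cite{Wall}: if $(W,\del_+W)$ is $l$-connected and $l\leq 2n-4$, then $W$ is built on $N$ from handles of index at most $2n-l-1$.

\subsection{Thin cobordisms}
Theorem~\ref{thm:CPP} gives no control over the size of a neighbourhood of the embedded manifold. This suggests the following notion.

\begin{Definition}
Let $(K,\ker\alpha)$ be a closed contact $(2n-3)$-manifold. An almost complex cobordism $(H,J)$ from $(K\times D^2,\ker(\alpha+\lambda_0))$ is \defin{thin} if it is Liouville as a cobordism from $(K\times D^2,\ker(\alpha+\epsilon\lambda_0))$ for arbitrarily small $\epsilon>0$.
\end{Definition}

\begin{Lemma}\label{lem:thin}
Let $(H,J)$ be thin, and let $W=(N\times I)\cup_eH$ for a smooth embedding $e\colon K\times D^2\to N$. Suppose that $J_W$ is an almost complex structure on $W$ which extends a contact structure $\xi$ on $N$, and that $J_W|_H$ is homotopic to $J$. Then $(W,J_W)$ is Liouville.
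\end{Lemma}

\begin{proof}
The homotopy restricts to a homotopy of almost contact structures from $e^*\xi$ to $\ker(\alpha+\lambda_0)$. This makes $e|_K$ a formal isocontact embedding with trivialized normal bundle. Apply Theorem~\ref{thm:CPP}, carrying the trivialization along, and then the contact neighbourhood theorem. We obtain an embedding $e'$, isotopic to $e$, which is contact for $\ker(\alpha+\epsilon\lambda_0)$, where $\epsilon$ is any sufficiently small number. Attach $H$ along $e'$. Since $e$ and $e'$ are joined through formal contact embeddings, the resulting structure is homotopic to $J_W$ relative to $N$.
\end{proof}

\begin{Proposition}\label{prop:low}
The trace of a stably complex handle of index $j\leq 2n-3$, attached to a contact $(2n-1)$-manifold, is Liouville.
\end{Proposition}

\begin{proof}
By Theorem~\ref{thm:E} we may assume that $j>n$, so $n\geq 4$. The attaching region $S^{j-1}\times D^{2n-j}$ contains $K\times D^2$, where $K=S^{j-1}\times S^{2n-2-j}$. Let $C$ be the $(2n-2)$-dimensional trace of the $j$-handle attached to $K$ along $S^{j-1}\times\{pt\}$. The given trace is then $(N\times I)\cup(C\times D^2)$.

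The manifold $C$ has the homotopy type of a $(2n-3)$-complex. Hence the fibration
\[ SO(2n-2)/U(n-1)\longrightarrow SO(2n)/U(n)\longrightarrow S^{2n-2} \]
shows that the almost complex structure on $C\times D^2$ is homotopic to a product $J_C\oplus i$. By Theorems~\ref{thm:BEM} and~\ref{thm:EM}, $J_C$ is represented by a Liouville form $\lambda_C$ which induces an overtwisted contact structure on $K$. The forms $\lambda_C+\epsilon\lambda_0$ show that $C\times D^2$ is thin, and Lemma~\ref{lem:thin} applies.
\end{proof}

For $j=2n-2$ this argument would need a Liouville cobordism $C$ with empty positive end, which Stokes' theorem forbids. We finish the section with two lemmas for later use. The first is a version of Theorem~\ref{thm:EM} in which $N$ may have boundary.

\begin{Lemma}\label{lem:localEM}
Let $(N,\xi)$ be connected and overtwisted. The trace of a stably complex handle of index $j\leq 2n-1$ attached to $N$ is Liouville, with an overtwisted disc in its positive boundary.
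\end{Lemma}

\begin{proof}
Keep the attaching region $N_h$ of the handle $h$ away from an overtwisted disc. By Proposition~\ref{prop:low}, applied to $N_h$, we may assume that $j\geq 2n-2$. Give the sphere $N^*=-\del h$ an overtwisted contact structure in the class determined by $h$. By Theorems~\ref{thm:BEM} and~\ref{thm:EM}, the cobordism $W^*=(N^*\times I)\cup_{N_h}h$ has a Liouville form $\lambda$.

The complement of $N_h$ in $N^*$ is a neighbourhood of a sphere $\ell$ of dimension $0$ or $1$. We claim that $\ell\times I$ is isotopic to an isotropic submanifold $C$ which is tangent to $Z$ near its ends. For arcs this is clear. For an annulus, first make the ends isotropic, so that the annulus has area zero. The manifold of unitary $2$-frames in $\C^n$ is $2$-connected, so Gromov's $h$-principle \cite{EMi} gives an isotropic immersion with these ends, and generically this is an embedding. It is isotopic to $\ell\times I$ because $W^*$ is $2$-connected and $2n\geq 6$.

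Choose a vector field $Z'$ tangent to $C$ and equal to $Z$ near $\del C$, all of whose trajectories run from one end to the other. The form $\lambda|_C$ is exact and vanishes near $\del C$, and each component of $\del_+W^*$ meets just one component of $C$. So there is a function $f$, locally constant near $\del W^*$, such that $\lambda+df=\iota_{Z'}\omega$ at the points of $C$. For the form $\lambda+df$, a neighbourhood of $\ell$ flows to $\del_+W^*$.

Removing this flow tube leaves a Liouville structure on $h$. It induces a contact structure on $N_h$ which is homotopic to $\xi|_{N_h}$ through almost contact structures. By Theorem~\ref{thm:BEM} this extends to a contact structure on $N$ which agrees with $\xi$ near $\del N$ and near the overtwisted disc, and which is isotopic to $\xi$ by an isotopy realizing the homotopy. We can therefore attach $h$ to $(N,\xi)$.
\end{proof}

\begin{Lemma}\label{lem:cancel}
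Let $M'=M\#(S^p\times S^q)$. Then $M\times I$ is obtained from $M'\times I$ by attaching a $(p+1)$-handle along $S^p$ in one end and a $(q+1)$-handle along $S^q$ in the other. A stable complex structure on $M'$ extends over these handles if it is trivial on the two spheres, with their product framings. If it is the sum of a structure $\zeta$ on $M$ and the standard one, then the extension can be taken to be $\zeta$.
\end{Lemma}

\begin{proof}
The manifold $M'$ is the level between a cancelling pair of handles in $M\times I$.
\end{proof}

\section{Symplectic divisors in Liouville cobordisms}\label{sec:divisors}

Let $A$ be the plumbing of two disc cotangent bundles of $S^{n-1}$, with zero sections $L_1$ and $L_2$. Fix a Liouville form $\lambda_A$ on $A$ which restricts to zero on both spheres. A \emph{flow box} for a contact form $\alpha$ is an embedded copy of $A\times[-\epsilon_0,\epsilon_0]$ on which $\alpha=\lambda_A+dz$.

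\begin{Proposition}\label{prop:divisor}
Let $(N,\ker\alpha)$ be a closed contact manifold, and let $N_0\subset N$ be a compact submanifold of codimension zero. Let $W$ be obtained from $N\times I$ by attaching a Liouville cobordism in the interior of $N_0$. Suppose that a flow box is given in a component of $N$ which is contained in $N_0$.

Then $W$ has a Liouville structure $\lambda$ in the same homotopy class, which is trivial over $N\setminus N_0$ and restricts to a constant multiple of $\alpha$ on $N$, and there is a function $F\colon W\to\C$ with regular zero set $V$, such that:
\begin{enumerate}
\item $\re F<0$ on $N$ and over the closure of $N\setminus N_0$.
\item $V$ is transverse to $\del_+W$, $(V,\lambda|_V)$ is a Liouville domain, and $dF$ orients its symplectic normal bundle positively.
\item If $\LL$ is a local system on $W$ with $H_i(W,\del_+W;\LL)=0$ for $i\leq n-2$, then $H^i(V;\LL)=0$ for $i\geq n$.
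\item For some neighbourhood $A'\subset A$ of $L_1\cup L_2$ there is an embedding $A'\times I\to W$ which pulls $\omega$ back to a multiple of $d\lambda_A$. It meets $N$ transversely in $A'\times\{0\}$, which is a graph over $A'$ in the flow box, and it meets $V$ exactly in $A'\times\{1\}$.
\end{enumerate}
\end{Proposition}

Divisors with contact boundary and a relative Lefschetz theorem are due to Presas \cite{Pre}. We need in addition that $V$ misses the negative end, stays over $N_0$, and satisfies (4). To arrange this we close up such a divisor with part of a page of the open book which it induces on $N$.

\begin{proof}
{\bf Step 1: the section.} Complete $W$ at both ends. Write $\lambda=\rho\alpha$ on the symplectization of $N=\{\rho=1\}$, and let $R$ be the Reeb field and $\xi=\ker\alpha$. Choose $h\colon N\to[0,1]$, supported in the interior of $N_0$, which equals $1$ near the attaching region and on the component containing the flow box.

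Slide $\del_+W$ along $Z$ to a hypersurface $N^+$. We require $N^+$ to be the graph $\rho=1+\delta h$ over a neighbourhood $O$ of the closure of $\{h<1\}$, and to be disjoint from $\{\rho<1+\delta\}$ elsewhere. Let $W_+$ be the compact region between $N$ and $N^+$; it has height zero over $\{h=0\}$. We identify $W$ with $([\frac12,1]\times N)\cup W_+$.

Fix a compatible cylindrical almost complex structure on the symplectization. Choose a compatible $J$ which agrees with it near $\{\rho\leq 1\}$ and over $O$, and which preserves $\ker\lambda|_{N^+}$ on the part of $N^+$ not lying over $\{h<1\}$. The distribution $\xi_J=TN^+\cap JTN^+$ is the kernel of a form $\alpha_J$ which differs from $\lambda|_{N^+}$ only where $dh\neq0$, and there by $O(\delta)$ in $C^1$. We fix $\delta$ so small that $d\alpha_J$ tames $J$ on $\xi_J$.

Give the trivial line bundle the connection $\nabla=d-ik\lambda$. From now on $k$ is large, all constants are independent of $k$, and norms refer to a fixed metric. We consider sections satisfying
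\begin{equation}\label{eq:AH}
|\nabla^ls|\leq C_0k^{l/2}\quad(l\leq 2),\qquad |\nabla^l\bar\del s|\leq C_0k^{l/2}\quad(l\leq 1).
\end{equation}

We start, as in \cite{AGM}, with a section concentrated along $L_1\cup L_2$. Identify a neighbourhood of the isotropic sphere $L_i$ symplectically with a neighbourhood of the zero section in $T^*L_i\times\C$, so that $J$ is standard along $L_i$ for the induced metric. There $\lambda=-y\,dx+\lambda_0+dg$ with $g|_{L_i}=0$. Let $w$ be the coordinate on $\C$, and put
\[ G=ig-\tfrac12|y|^2-\tfrac14|w|^2. \]
Then $dG-i\lambda$ vanishes along $L_i$, and its $(0,1)$-part vanishes to second order. Therefore $e^{kG}$, multiplied by a fixed cut-off function, is a section $\sigma_i$ which satisfies \eqref{eq:AH} and equals $1$ on $L_i$.

At a point of $L_1$ at distance $t$ from $L_1\cap L_2$ we have $|\sigma_2|\leq e^{-c_0kt^2}$ for some $c_0>0$, and $|\sigma_2-1|=O(k^{1/2}t)$. The same holds with the indices exchanged. Hence $\re(\sigma_1+\sigma_2)$ has a positive lower bound on $L_1\cup L_2$ which is independent of $k$.

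By the theorem of Donaldson and Auroux \cite{Don,Aur}, such a section becomes uniformly transverse to zero on a given compact set after adding a section which satisfies \eqref{eq:AH} with an arbitrarily small constant. By \cite[Section~2.2]{Moh} the same is true for transversality along the complex tangencies of a compact real hypersurface. These conditions are open, so we can achieve them in turn. We get $\eta>0$ and sections $s$ satisfying \eqref{eq:AH} such that $\re s>2\eta$ on $L_1\cup L_2$ and, wherever $|s|\leq\eta$,
\begin{equation}\label{eq:trans}
\begin{gathered}
|\del s|\geq\eta k^{1/2}\ \text{ on } W_+,\\
\bigl|\del s|_\xi\bigr|\geq\eta k^{1/2}\ \text{ on } N,\qquad
\bigl|\del s|_{\xi_J}\bigr|\geq\eta k^{1/2}\ \text{ on } N^+.
\end{gathered}
\end{equation}

{\bf Step 2: the page.} On $N\cap\{|s|>\eta/8\}$ put $\vartheta=\arg s$ and $\nabla s/s=u+iv$. Then $d\log|s|=u$ and $d\vartheta=k\alpha+v$. By \eqref{eq:AH}, the forms $u$ and $v$ are $O(k^{1/2})$ with derivatives $O(k)$, while $(v+u\circ J)|_\xi$ is $O(1)$ with derivative $O(k^{1/2})$. In particular $d\vartheta(R)=k+O(k^{1/2})$, so $P=\{\vartheta=0\}$ is a hypersurface transverse to $R$.

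Fix a function $c\geq0$ on $N$ which vanishes near the support of $h$ and exceeds $2C_0$ near the closure of $N\setminus N_0$. Fix also $\tilde c\geq\eta/4$ which equals $c$ where $c\geq\eta/2$ and is at most $\eta/2$ elsewhere. After multiplying both by a generic constant close to $1$, Sard's theorem and \eqref{eq:trans} show that $0$ is a regular value of $s-c$ on $N$, and of the restriction to $P$ of
\[ \phi=\log|s|-\log\tilde c. \]

Let $\Phi$ be the endomorphism of $TN$ with $\Phi|_\xi=J$ and $\Phi R=0$, and let $\pi$ be the projection onto $\ker d\vartheta$ along $R$. Then $J_P=\pi\Phi$ is an almost complex structure on $P$ which is compatible with $d\alpha$. Define
\[ \alpha'=\frac{d\vartheta+d\phi\circ\pi\Phi}{d\vartheta(R)}. \]
We have $\alpha'(R)=1$. On $\xi$ the numerator equals
\[ (v+u\circ J)-d\log\tilde c\circ J-\frac{d\phi(R)}{d\vartheta(R)}\,v\circ J, \]
which is $O(1)$ with derivative $O(k^{1/2})$. Consequently
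\begin{equation}\label{eq:alpha}
|\alpha'-\alpha|=O(k^{-1}),\quad |d\alpha'-d\alpha|=O(k^{-1/2}),\quad
\alpha'|_P=\frac{d\phi\circ J_P}{d\vartheta(R)}.
\end{equation}

It follows that $d\alpha'$ tames $J_P$. At a critical point of $-\phi|_P$, the Hessian $\mathsf H$ therefore satisfies $\mathsf H(e)+\mathsf H(J_Pe)>0$ for $e\neq0$. So a Morse function close to $-\phi|_P$ has indices at most $n-1$, and $P\cap\{\phi\geq0\}$ has the homotopy type of an $(n-1)$-complex. The same is true of
\[ P_c=\{x\in N\mid s(x)-c(x)\in[0,\infty)\}, \]
because by \eqref{eq:trans} the linear path from $\tilde c$ to $c$ gives an isotopy between the two.

{\bf Step 3: the divisor.} Fix $\kappa>2C_0$ and define
\[
F(\rho,x)=s(x)-c(x)-\kappa(1-\rho)\ \text{ for }\rho\leq1,\qquad F=s\ \text{ on } W_+\setminus N.
\]
This function is continuous and satisfies (1). Its zero set is regular, symplectic and positively cooriented wherever the bracket
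\[ B(F)=\frac{n\,d(\re F)\wedge d(\im F)\wedge\omega^{n-1}}{\omega^n} \]
is positive. At the zeros of $s$ in $W_+$ we have $B(s)>0$ by \eqref{eq:AH} and \eqref{eq:trans}. At a zero of $F$ with $\rho\leq1$, the number $s(x)$ is real and non-negative, and with suitably normalized norms
\[ B(F)=\rho^{-1}\bigl(|\del F|_\xi|^2-|\bar\del F|_\xi|^2\bigr)+\kappa\bigl(k\,s(x)+O(k^{1/2})\bigr). \]
Here $\bar\del F|_\xi=O(1)$. If $s(x)\leq\eta$, the first term is bounded below by a positive multiple of $k$. If $s(x)\geq\eta$, the second is. So $B(F)>0$ in both cases.

The function $F$ has a crease along $N$ over the support of $h$. For fixed tangential derivatives, $B$ is an affine function of $\del_\rho F$. We can therefore smooth the crease by interpolating between the two formulas in a very thin layer below $N\cap\{c=0\}$, and keep $B(F)>0$ along the zero set. This changes neither $F|_{N^+}$ nor the topology of $V=F^{-1}(0)$.

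{\bf Step 4: convexity.} The boundary of $V$ is $K^+=\{s=c\}\subset N^+$. Take a function $\chi$ which is $0$ on $[0,\eta/2]$ and $1$ on $[3\eta/4,\infty)$, and put
\[ \alpha^+=\alpha_J+\chi(|s|)\,\chi(c)\,(\alpha'-\alpha). \]
The correction is supported where $N^+=N$. It is $O(k^{-1})$, with differential $O(k^{-1/2})$.

At a point of $K^+$ with $c\leq\eta$, the restriction of $dF$ to $\ker\alpha^+$ is $\del s|_{\xi_J}+O(1)$. At a point with $c\geq\eta$ we have $\alpha^+=\alpha'$ and $dF=s\,(d\phi+i\,d\vartheta)$ on $TN$. On $\ker\alpha'$ we then have
\[ d\phi\wedge d\vartheta=-\mu\wedge(\mu\circ\Phi),\qquad\text{where }\mu=d\phi\circ\pi\neq0. \]
In both cases $dF$ maps $\ker\alpha^+$ onto $\C$, its kernel is within $O(k^{-1/2})$ of a complex hyperplane of $\xi_J$, and it induces the complex orientation on the quotient. Since $\omega$ and $d\alpha_J$ both tame $J$ on $\xi_J$, every convex combination $\Omega$ of $\omega$ and $d\alpha^+$ satisfies
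\begin{equation}\label{eq:weak}
\alpha^+\wedge\Omega^{n-1}>0\ \text{ on } N^+,\qquad \alpha^+\wedge\Omega^{n-2}>0\ \text{ on } K^+=\del V.
\end{equation}

Take a thin collar $(-\epsilon,0]\times N^+$ in which $V$ is a product, with coordinate $t$ equal to $\rho-1$ over $N\setminus N_0$. Replace $\lambda$ by $\lambda+f(t)\alpha^+$, where $f\geq0$ vanishes near $-\epsilon$ and $f'\geq C_1f$. The top power of its differential is
\[ (\omega+f\,d\alpha^+)^n+nf'\,dt\wedge\alpha^+\wedge(\omega+f\,d\alpha^+)^{n-1}. \]
Relative to $\omega^n$, the first term is at least $1-C_2f(1+f)^{n-1}$. By \eqref{eq:weak} the second is at least $C_3f'(1+f)^{n-1}$ with $C_3>0$. (In this paragraph $k$ is fixed.) So the new form is symplectic when $C_1$ is large, and in the same way so is its restriction to $V$. When $f(0)$ is large it restricts to positive contact forms on $N^+$ and $K^+$. This proves (2), and scaling $f$ to zero shows that the homotopy class is unchanged. In the remaining steps $\lambda$ and $\omega$ denote the original forms.

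{\bf Step 5: cohomology.} Push $N^+$ outwards very slightly, to a hypersurface $N'$ on which \eqref{eq:trans} still holds with a slightly smaller constant. Let $W'$ be the cobordism between $N$ and $N'$, and put $V'=W'\cap s^{-1}(0)$. On $W'\setminus V'$ consider the proper function
\[ f=-\log|s|+C_4k^{1/2}\beta, \]
where $\beta$ is a fixed function equal to $\rho$ near $N$.

By \eqref{eq:trans}, the critical points of $f|_N$ have $|s|\geq\eta$. We choose $C_4$ so large that $f$ increases inwards at these points. The cells they contribute to $W'\setminus V'$ then lie in $N\setminus V'$.

Again by \eqref{eq:trans}, $|s|$ is uniformly bounded below at the critical points of $f$ and of $f|_{N'}$. At these points \eqref{eq:AH} gives $df=O(k^{1/2})$ and $-d(df\circ J)=k\omega+O(k^{1/2})$. So the Hessian has positive Hermitian part on $TW'$ at an interior critical point, and on the complex tangencies at a critical point on $N'$. In both cases the index, after a small perturbation, is at most $n$.

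Thus $W'\setminus V'$ is obtained from $N\setminus V'$ by attaching cells of dimension at most $n$. By duality $H_i(W',V'\cup N';\LL)=0$ for $i<n$. Under the hypothesis of (3) this gives $H_i(V',V'\cap N';\LL)=0$ for $i\leq n-2$. Now $V_-=V\cap\{\rho\leq1\}$ is homeomorphic to $P_c$, and by excision and duality
\[ H^i(V,V_-;\LL)\cong H^i(V',V'\cap N;\LL)\cong H_{2n-2-i}(V',V'\cap N';\LL)=0 \]
for $i\geq n$. Together with Step 2 this proves (3).

{\bf Step 6: the hypersurface in (4).} On the component containing the flow box we have $c=0$. Following the Reeb flow for time $O(k^{-1})$ changes $|s|$ by $O(k^{-1/2})$, while $\vartheta$ moves at speed $k+O(k^{1/2})$. Since $\re s>2\eta$ on $L_1\cup L_2$, the set $P\cap\{|s|>\eta\}$ contains a graph over a neighbourhood $A'$ of $L_1\cup L_2$.

The characteristic foliation of $[\frac12,1]\times P$ is spanned by $\rho\del_\rho-Z_P$, where $Z_P$ is the Liouville field of $\alpha|_P$. By \eqref{eq:trans} and \eqref{eq:alpha}, $|s|$ increases along $-Z_P$ on the level $|s|=\eta$. So the characteristics which start from the graph at $\rho=\frac12$ remain in $\{|s|>\eta\}$. Along them $F$ is real, negative at $\rho=\frac12$ and positive at $\rho=1$. They therefore reach $V$, and they cross it transversely within $[\frac12,1]\times P$ because $V$ is symplectic. Stopping at the first crossing gives the required embedding. It is disjoint from the layers altered in Steps 3 and 4.
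\end{proof}

\section{Liouville structures after stabilization}\label{sec:stable}

In this section we prove the following result. Theorem~\ref{thm:stable} is the case $N=\emptyset$.

\begin{Theorem}\label{thm:stable-rel}
Let $(W,\zeta)$ be a connected stably complex cobordism of dimension $2n\geq6$ from a contact manifold $(N,\xi)$, with $\del_+W\neq\emptyset$. Then $W\# r(S^n\times S^n)$ is Liouville for some $r\geq0$.
\end{Theorem}

\subsection{An overtwisted sphere}
Let $\tau_i$ be the Dehn twist of $A$ along $L_i$, and let $S_{ot}$ be the contact open book with page $A$ and monodromy $\tau_1\tau_2^{-1}$. We use an adapted contact form which has a flow box around one page.

\begin{Lemma}\label{lem:Sot}
\begin{enumerate}
\item $S_{ot}$ is overtwisted. As a stably complex manifold it is the boundary of $D^{2n}$.
\item Let $a=\tau_1$ and $b=\tau_1\tau_2$. Then $bab^{-1}a^{-1}$ is symplectically isotopic, with compact support, to the inverse of the monodromy.
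\item Any stable complex trivialization of $TS_{ot}$ restricts to a trivialization over $A$ which $\tau_1$ and $\tau_2$ preserve up to compactly supported homotopy.
\end{enumerate}
\end{Lemma}

\begin{proof}
The open book is a negative stabilization, so it is overtwisted \cite{CMP}. It is also a positive stabilization of $(T^*S^{n-1},\tau^{-1})$. Reflecting the angular coordinate identifies this last manifold with the standard sphere $(T^*S^{n-1},\tau)$, carrying the opposite stable complex structure. This gives (1). Part (2) follows from the braid relation $\tau_1\tau_2\tau_1\simeq\tau_2\tau_1\tau_2$; see \cite{Sei}.

For (3), view $A$ as the Milnor fibre of the $A_2$-singularity. The trivialization $TA\oplus\C\cong\C^n$ extends over all the regular fibres of a Morsification, so the monodromies $\tau_i$ preserve it in the stated sense. It therefore extends over $S_{ot}$. Any two trivializations over a sphere are homotopic away from a point.
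\end{proof}

\subsection{Surgery along the divisor}
Let $T_0$ be a torus with an open disc removed, and let $\psi_0$ be the monodromy of the trefoil, equal to the identity near $\del T_0$. Put $\mathcal H=T_0\times I$ and $\psi=\psi_0\times\mathrm{id}$. Write $\del\mathcal H=\Sigma\cup D^2$, where the disc lies in $\del T_0\times I$. The surface $\Sigma$ has genus two, and $\psi$ acts on $H^1(\Sigma)$ with characteristic polynomial $(t^2-t+1)^2$. Hence
\begin{equation}\label{eq:psi}
1-\psi^*\ \text{ is invertible on } H^1(\Sigma;\Z)\text{ and on }H^1(\mathcal H;\Z).
\end{equation}

Let $W$, $F$ and $V$ be as in Proposition~\ref{prop:divisor}, and let $\theta\colon V\to S^1$ be a map. Frame $V$ by $dF$. Define $W^\Sigma$ by replacing $V\times D^2$ with the pull-back under $\theta$ of the mapping torus of $\psi|_\Sigma$. Collapsing the complement of a collar in each fibre gives a map $\varrho\colon W^\Sigma\to W$.

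\begin{Lemma}\label{lem:surgery}
The cobordism $W^\Sigma$ has a Liouville structure, unchanged near $N$ and trivial over $N\setminus N_0$, with the following properties.
\begin{enumerate}
\item It contains a symplectic product $A'\times\Sigma'$, after shrinking $A'$. Here $\Sigma'$ is the union of $\Sigma$ and a strip attached by one end. The product meets $N$ in $A'$ times the other end of the strip, and this intersection lies in the flow box.
\item There is a stably complex cobordism $C$ from $\del_+W^\Sigma$ to $\del_+W$, built from handles of index at most $n$. The map $\varrho$ extends to $W^\Sigma\cup C$ by an $n$-connected retraction $C\to\del_+W$, and the stable complex tangent bundle of $W^\Sigma\cup C$ is pulled back from $W$. Over $N\setminus N_0$ the cobordism $C$ is a product.
\end{enumerate}
\end{Lemma}

\begin{proof}
Complete $W$ at the positive end, extend $V$ by the cylinder over $\del V$, and round the corner as in Step 3 above. The contact and symplectic neighbourhood theorems give a neighbourhood $\widehat V\times D^2(\epsilon)$ of the completed divisor on which $\lambda=\lambda_V+\lambda_0$, after a compactly supported exact change of $\lambda$ near $V$.

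The hypersurface of Proposition~\ref{prop:divisor}(4) has a neighbourhood which is the symplectic product of $A'$ and a strip, with one end in $N$, in which $V$ is $A'\times\{pt\}$. We choose the neighbourhood of $\widehat V$ to extend this product structure. Then (1) will hold.

Give $\Sigma$ a Liouville form $\lambda_\Sigma$ which agrees with $(D^2(\epsilon),\lambda_0)$ near the boundary. After an isotopy of $\psi$ we have $\psi^*\lambda_\Sigma=\lambda_\Sigma+df$, where $f$ vanishes near $\del\Sigma$. Extend $\theta$ invariantly over the end of $\widehat V$. For a suitable step function $\beta$, the form
\[ \lambda_V+\lambda_\Sigma+d\bigl(\beta(\theta)f\bigr) \]
is well defined on the $\Sigma$-bundle, and it glues to $\lambda$. Let $\rho$ be the radial coordinate on the end of $\widehat V$. The Liouville field of this form satisfies $d\rho(Z)=\rho+O(1)$. So truncating far enough out gives a Liouville cobordism.

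For (2), let $\mathcal W$ be the union of $W\times I$ and the corresponding $\mathcal H$-bundle over $V$, attached along $V\times D^2$. This is a bordism from $W$ to $W^\Sigma$, and $\varrho$ extends to a retraction $\mathcal W\to W$. By \eqref{eq:psi}, the mapping torus of $\psi$ on $\mathcal H$ has no cohomology relative to $S^1\times D^2$. So its vertical tangent bundle is trivial relative to $S^1\times D^2$, and $T\mathcal W\cong\varrho^*TW\oplus\R$. This gives $\mathcal W$ a stable complex structure pulled back from $W$.

We claim that on $W^\Sigma$ this structure is homotopic to the symplectic one. On the $\Sigma$-bundle, each of the two is the sum of the structure of $V$ and a structure on the vertical tangent bundle of the mapping torus $E$ of $\psi|_\Sigma$. Their difference therefore factors through a map $E/\del E\to SO/U$. The first three homotopy groups of $SO/U$ are $0,\Z,0$. By \eqref{eq:psi}, the collapse $E/\del E\to D^2/\del D^2$ is an isomorphism on $H^2$. So the difference factors, up to homotopy, through $\varrho$ followed by the Pontryagin--Thom map $W\to S^2$ of the framed submanifold $V$. This last map factors up to homotopy through $F\colon W\to\C$. By Proposition~\ref{prop:divisor}(1) it is null-homotopic relative to $N$ and to the region over $N\setminus N_0$. This proves the claim.

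The part of $\mathcal W$ over $\del_+W$ is thus a stably complex cobordism from $\del_+W^\Sigma$ to $\del_+W$, whose structure is pulled back by a retraction onto $\del_+W$. Discard the product part over $N\setminus N_0$. By surgery below the middle dimension \cite[Proposition~2.6]{BCS1} we make the retraction $n$-connected on each component. The resulting cobordism is $(n-1)$-connected relative to its positive end, so Wall's theorem gives the bound on the indices. Restoring the product part gives $C$.
\end{proof}

\subsection{Removing the overtwisted end}

\begin{proof}[Proof of Theorem~\ref{thm:stable-rel}]
The cobordism $W$ is built from handles of index at most $2n-1$. By Proposition~\ref{prop:low} and induction, it suffices to treat one handle of index $j\in\{2n-2,2n-1\}$, with $N$ its attaching region. Then $W$ is a disc, once corners are rounded.

{\bf Step 1: a round handle.} Introduce a cancelling pair of handles of indices $j-2$ and $j-1$, disjoint from the given handle. The $(j-2)$-handle is Liouville by Proposition~\ref{prop:low}. The other two handles are attached independently. By Asimov's fundamental lemma \cite{Asi} they combine to a round handle $S^1\times D^{j-1}\times D^{2n-j}$, attached along
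\[ N_1=S^1\times S^{j-2}\times D^{2n-j}. \]
Let $\theta$ be the projection of the round handle to $S^1$.

Remove a ball $B$ from the round handle and identify $\del B$ with $S_{ot}$, using Lemma~\ref{lem:Sot}(1). We obtain a stably complex cobordism from $N_0=N_1\sqcup S_{ot}$. It consists of a $1$-handle joining the two components, followed by handles of indices $j-1$ and $j$. It is Liouville by Theorem~\ref{thm:E} and Lemma~\ref{lem:localEM}.

{\bf Step 2: surgery.} By Theorem~\ref{thm:BEM}, the contact structure of $N_1$ extends to the closed manifold $\del(N_1\times I)$. The map $\theta$ extends as well. So we can apply Proposition~\ref{prop:divisor} and Lemma~\ref{lem:surgery}, with the flow box in $S_{ot}$. All the changes take place over $N_0$, so we may regard them as changes to $W\setminus B$. By Theorem~\ref{thm:E} we obtain a Liouville cobordism
\[ W_1=(W\setminus B)^\Sigma\cup C \]
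from $N\sqcup S_{ot}$, which has the same stably complex boundary as $W\setminus B$. Its stable complex tangent bundle is trivial, since it is pulled back from $W$.

We claim that $W_1$ is $(n-1)$-connected. By van Kampen's theorem, the fundamental group of $(W\setminus B)^\Sigma$ is normally generated by loops in the fibres $\Sigma$. Every component of $V$ has boundary, because $V$ is exact. So these loops can be moved into the positive boundary, and they die in $C$. Thus $W_1$ is simply connected.

Let $\LL$ be the pull-back under $\theta$ of the local system with fibre $H^1(\Sigma)$ and monodromy $\psi^*$. By \eqref{eq:psi} we have $H_*(S^1;\LL)=0$. Hence the round handle has no $\LL$-homology relative to its positive boundary, and removing $B$ affects only degrees at least $2n-1$. Proposition~\ref{prop:divisor}(3) now gives $H^i(V;\LL)=0$ for $i\geq n$. Fill $B$ back in. The Leray spectral sequence of $\varrho$ gives the exact sequence
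\[ H^i(W)\longrightarrow H^i(W^\Sigma)\longrightarrow H^{i-1}(V;\LL). \]
So $H^i(W^\Sigma)=0$ for $i>n$, and therefore $H^i(W_1\cup B)=0$ for $i>n$. The boundary of $W_1\cup B$ is a sphere, and the claim follows by duality.

{\bf Step 3: changing the monodromy.} Consider the product $A'\times\Sigma'\subset W_1$. Choose disjoint arcs $\ell_1,\ell_2\subset\Sigma'$ whose endpoints alternate along the free end of the strip; this is possible because $\Sigma$ has positive genus. Represent $a$ and $b$ by products of Dehn twists supported in a very small neighbourhood of $L_1\cup L_2$. Cut $W_1$ along $A'\times\ell_1$ and $A'\times\ell_2$, and reglue by $a$ and $b$. We choose the labels and coorientations so that the holonomy along the end of the strip is $g=bab^{-1}a^{-1}$. Call the resulting symplectic manifold $W_2$. In it, $A'\times\Sigma'$ has been replaced by a flat bundle.

The plumbing $A$ is simply connected with connected boundary. So $a$ and $b$ change any primitive of $d\lambda_A$ by the differential of a compactly supported function. Interpolating across the cuts shows that the symplectic form of $W_2$ has a primitive which is unchanged outside the flat bundle.

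The boundary component $S_{ot}$ has been changed by inserting the holonomy $g$ in the flow box. We have $g^*\lambda_A=\lambda_A+df$, and $f$ is as small as we like if the supports are small enough. Hence, for a step function $\beta$, the form $\lambda_A+dz+d(\beta(z)f)$ defines a positive contact form on the new component. It is a primitive of the symplectic form there, up to a constant factor. It is adapted to the open book with monodromy $g\tau_1\tau_2^{-1}$, and by Lemma~\ref{lem:Sot}(2) this monodromy is isotopic to the identity. So the new component is the contact manifold $\del(A\times D^2)$.

This manifold is simply connected, so after an exact correction near it the global primitive restricts to the contact form just found. We can now glue in the filling, and obtain a Liouville cobordism
\[ W_3=(A\times D^2)\cup W_2 \]
from $N$ alone. It has the same stably complex boundary as $W$.

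{\bf Step 4: the topology of $W_3$.} Let $O$ be the complement of a regular neighbourhood of $(L_1\cup L_2)\times(\ell_1\cup\ell_2)$ containing the support of the regluing. It is a common subset of $W_1$ and $W_2$. Each of these is obtained from $O$ by attaching cells of dimension at least $n$, and the $n$-cells are the normal discs of the cylinders $L_i\times\ell_{i'}$.

Since $W_1$ is $(n-1)$-connected, $O$ is $(n-2)$-connected and $H_{n-1}(O)$ is generated by the boundaries of these discs. In $W_2$ each such sphere lies in a neighbourhood of a fibre of the flat bundle. So $H_{n-1}(W_2)$ is a quotient of the coinvariants of $H_{n-1}(A)$ under the group generated by $a$ and $b$. This group contains $\tau_1$ and $\tau_2$, and
\[ \tau_1[L_2]=[L_2]\pm[L_1],\qquad \tau_2[L_1]=[L_1]\pm[L_2]. \]
The coinvariants therefore vanish, and $W_2$ is $(n-1)$-connected.

By Lemma~\ref{lem:Sot}(3), the stable complex trivialization of $TW_1$ induces one of $TW_2$. Gluing in $A\times D^2$ adds only cells of dimension at least $n+1$. So $W_3$ is $(n-1)$-connected and its stable complex tangent bundle is trivial over the $n$-skeleton. As $\del W_3$ is a sphere, $W_3$ consists of a $0$-handle and $r$ handles of index $n$, for some $r$, and its stable complex tangent bundle is trivial.

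Write $W_3=W\#\Theta$, where $\Theta=W_3\cup_\del(-W)$ is a closed stably complex manifold. The manifold $W\#\Theta\#(-\Theta)$ is obtained from $W_3$ by attaching $n$-handles, so it is Liouville by Theorem~\ref{thm:E}. Finally,
\[ \Theta\#(-\Theta)=\del(W_3\times I)\quad\text{and}\quad W_3\times I\cong\natural\, r(S^n\times D^{n+1}). \]
Since $\pi_n(SO(n+1))\to\pi_n(SO)$ is onto, the last diffeomorphism can be chosen to match the stable framings. Hence $\Theta\#(-\Theta)\cong\# r(S^n\times S^n)$ as stably complex manifolds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fill}]
The odd complex bordism groups vanish, so $\bigsqcup M_i$ bounds a connected stably complex manifold. Theorem~\ref{thm:stable} gives a connected Liouville domain which induces on each $M_i$ a contact structure in the stable class of $\varphi_i$. Almost contact structures in the same stable class are related by an almost complex cobordism with handles of index at most $n$, by \cite[Lemma~3.6]{BCS1}. We attach these cobordisms using Theorem~\ref{thm:E}.
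\end{proof}

\section{Handles of codimension two}\label{sec:codim2}

In this section $n\geq4$. We prove the following relative form of Theorem~\ref{thm:main}.

\begin{Theorem}\label{thm:main-rel}
Let $(W,\zeta)$ be a stably complex cobordism of dimension $2n\geq8$ from a contact manifold $(N,\xi)$. If the pair $(W,\del_+W)$ is $1$-connected, then $(W,\zeta)$ is Liouville.
\end{Theorem}

Everything reduces to a single model.

\begin{Proposition}\label{prop:thin}
Give $S^{2n-3}$ its standard contact form. The handle $D^{2n-2}\times D^2$, viewed as a cobordism from $S^{2n-3}\times D^2$, is thin for some almost complex structure.
\end{Proposition}

We first deduce the theorems from it.

\begin{proof}[Proof of Theorems~\ref{thm:main-rel} and~\ref{thm:main}]
By Wall's theorem, $W$ is built on $N$ from handles of index at most $2n-2$. Those of index at most $2n-3$ are Liouville by Proposition~\ref{prop:low}. A handle is contractible, so any two almost complex structures on it with the same orientation are homotopic. Hence the handles of index $2n-2$ are Liouville by Proposition~\ref{prop:thin} and Lemma~\ref{lem:thin}. This proves Theorem~\ref{thm:main-rel}. Theorem~\ref{thm:main} is the case $N=\emptyset$, since in this range of indices the stable class determines the almost complex structure.
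\end{proof}

\subsection{Two building blocks}
The first block is a planar surface which contains a large standard disc, and whose boundary circles are parallel to exact circles with small primitives.

\begin{Lemma}\label{lem:planar}
For all $\delta,R>0$ there is a connected planar Liouville surface $(S,\lambda_S)$, with boundary circles $\gamma_1,\dots,\gamma_M$, whose interior contains:
\begin{enumerate}
\item a disc $D^2(R)$ on which $\lambda_S=\lambda_0$;
\item annuli $\mathcal A_i=S^1\times[-\delta',\delta']$ on which $\lambda_S=p\,dq+df_i$ with $|f_i|\leq\delta$.
\end{enumerate}
Each $\mathcal A_i$ is parallel to $\gamma_i$ in a collar of $\gamma_i$ which misses $D^2(R)$. The indices can be given signs so that collars of the same sign are disjoint.
\end{Lemma}

\begin{proof}
Start with the annulus $\{|p|\leq2\}$ in $T^*(\R/2\pi\Z)$. Add to $p\,dq$ an exact form, supported near the points $(q,p)=(0,0)$ and $(\pi,0)$, so that it becomes the standard radial form on small discs about these points. The collars
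\[ \{p\geq\cos2q-\tfrac14\}\quad\text{and}\quad\{p\leq-\cos2q+\tfrac14\} \]
miss the support of this change. Near the circle $p=\pm\cos2q$ the form is $(p\mp\cos2q)\,dq\pm\frac12d(\sin2q)$.

View the annulus as a sphere with two discs removed. Let $S$ be its preimage in the cyclic cover of degree $d$ branched at the two points, and let $\lambda_S$ be $\delta$ times the pulled-back form. In suitable polar coordinates this form equals $\lambda_0$ near each branch point, on a disc whose area is proportional to $\delta d$. Each of the two collars lifts to $d$ disjoint copies of itself. It remains to take $d$ large.
\end{proof}

Let $X=S^{2n-4}$, and let $T\to S^2$ be the non-trivial linear $S^{2n-5}$-bundle. Let $T^\bullet$ be the complement of an open disc in $T$, so that $\del T^\bullet=X$. The second block is the pull-back $Q\to T^\bullet$ of the Hopf fibration. Its boundary is $S^1\times X$.

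\begin{Lemma}\label{lem:Q}
Relative to the boundary, $Q\cong(D^2\times X)\#(S^3\times S^{2n-5})$.
\end{Lemma}

\begin{proof}
The circle bundle over all of $T$ is a linear sphere bundle over $S^3$, so it is $S^3\times S^{2n-5}$. Thus $Q$ is the exterior of a framed circle in this manifold, and the circle lies in a ball. There are two framings. The assertion holds for the one which makes $Q\cup(D^2\times X)$ spin.

Frame the stable tangent bundle along $\del Q$ invariantly under the circle action. A disc in $Q$ bounded by a fibre projects to a generator of $H_2(T)$. The stable tangent bundle of $Q$ is pulled back from $T$, which is not spin, so this disc has relative $w_2$ equal to $1$. The disc $D^2\times\{pt\}$ also has relative $w_2$ equal to $1$. Hence $w_2$ vanishes on their union.
\end{proof}

The stable tangent bundle of $T$ is pulled back from $S^2$. So for each odd integer, $T$ has a stable complex structure pulled back from $S^2$ whose first Chern class is that integer.

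\subsection{Construction of the thin handle}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
Fix a small $\epsilon>0$. We use coordinates $(z,u,w)$ on $\C\times\C^{n-2}\times\C$.

{\bf Step 1: a Liouville domain.} Attach a $(2n-4)$-handle to the unit ball of $\C^{n-2}\times\C$ along the sphere $\{w=0\}$, so as to obtain $X\times D^2$. Give it the stable complex structure of its standard framing. Apply Theorem~\ref{thm:stable-rel} in dimension $2n-2\geq6$, with attaching region inside $\{|w|<\epsilon|u|\}$. We get a Liouville domain
\[ U\cong(X\times D^2)\# r(S^{n-1}\times S^{n-1}) \]
which contains the unit ball. Its boundary $X\times S^1$ can be taken to contain the part of the unit sphere where $|w|\geq\epsilon|u|$.

Let $\alpha$ be the contact form on $\del U$, and let $\varphi^t$ be its Reeb flow. Choose disjoint neighbourhoods $N_\pm\cong X\times I$ of the hypersurfaces $X\times\{\pm1\}$. Choose $\delta$ so that $\varphi^t(N_+)\cap\varphi^{t'}(N_-)=\emptyset$ for $|t|,|t'|\leq\delta$. Let $S$ be given by Lemma~\ref{lem:planar} for this $\delta$ and $R=1/\epsilon$. For each $i$, taking the sign assigned to $i$, the map
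\begin{equation}\label{eq:attach}
\mathcal A_i\times N_\pm\longrightarrow S\times\del U,\qquad (y,x)\longmapsto\bigl(y,\varphi^{-f_i(y)}(x)\bigr),
\end{equation}
pulls $\lambda_S+\alpha$ back to $p\,dq+\alpha$. These contact embeddings have disjoint images.

View $T^\bullet\times I$ as a cobordism from $N_\pm$. Give it one of the stable complex structures just described, with first Chern class an odd integer $m_i$ to be chosen later. This structure extends that of $N_\pm$, since both are trivial on $X$. By Theorem~\ref{thm:stable-rel} again,
\[ G_i=(T^\bullet\times I)\# r_i(S^{n-1}\times S^{n-1}) \]
has a sutured Liouville form $\lambda_i$, which we may take to restrict to $\alpha$ on $N_\pm$.

Let $E_i\to G_i$ be the circle bundle induced by $Q$, with a connection form $a_i$ equal to $dq$ near $N_\pm$. After decreasing $\delta'$, the form $\lambda_i+p\,a_i$ on $E_i\times[-\delta',\delta']$ has symplectic differential. Its Liouville field satisfies $dp(Z)=p$, and along $\{p=0\}$ it covers the Liouville field of $G_i$. So for small $\delta'$ this is a sutured Liouville cobordism from $\mathcal A_i\times N_\pm$. Its stable complex structure is pulled back from $G_i$. We attach all these cobordisms to $S\times U$ by \eqref{eq:attach}, and call the resulting Liouville domain $W'$.

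{\bf Step 2: the negative end is small.} The product of $D^2(R)$ with the unit ball lies in $W'$, and the Liouville field is radial there. Let $B$ be a small round ball about the origin. Consider a point of $\del B$ with $|w|\geq2\epsilon|(z,u)|$. Its trajectory is radial until $|(u,w)|=1$, and at that moment $|z|\leq1/(2\epsilon)<R$. So it reaches $D^2(R)\times\del U$, where nothing has been attached, and leaves $W'$.

Remove $B$ and these trajectories, and take the closure. We obtain a Liouville cobordism $H'$ from
\[ \{|w|\leq2\epsilon|(z,u)|\}\cap\del B\;\cong\;\bigl(S^{2n-3}\times D^2,\ \ker(\alpha_{std}+4\epsilon^2\lambda_0)\bigr). \]
The set removed is a tubular neighbourhood of the disc $\Delta_0=\{z=0,\ u=0\}$, which is a fibre of $X\times D^2$.

{\bf Step 3: simplifying the topology.} We show that $W'$ can be turned into $S^{2n-2}\times D^2$, with $\Delta_0$ a fibre, by attaching stably complex handles of index at most $2n-3$ away from $\del\Delta_0$. By Proposition~\ref{prop:low} the same handles can be attached to $H'$ as a Liouville cobordism, and they turn it into $D^{2n-2}\times D^2$.

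Let $Y$ be the union of $S\times X$ and $M$ copies of $Q$. By Lemma~\ref{lem:Q},
\[ Y\cong(S^2\times X)\# M(S^3\times S^{2n-5}), \]
where $S^2$ is $S$ with its boundary circles capped off. Write $U=(X\times D^2)\natural\Pi$, where $\Pi$ is $\# r(S^{n-1}\times S^{n-1})$ minus an open disc. We form the boundary sum along a disc $D^{2n-3}$ which misses $N_\pm$ and $\del\Delta_0$.

(a) Apply Lemma~\ref{lem:cancel} to $G_i\times[-\delta',\delta']$, and extend the circle bundle over the new handles. This removes the summands $S^{n-1}\times S^{n-1}$ of $G_i$. In the total space it uses handles of indices $n$ and $n+1$, and $n+1\leq2n-3$. Now slide the attaching regions \eqref{eq:attach} along the collars to neighbourhoods of $\gamma_i\times X\times\{0\}$. This identifies the result with
\[ (Y\times D^2)\cup_{S\times D^{2n-3}}(S\times\Pi). \]

(b) Let $\Delta\subset S^2$ be the disc obtained from $S$ by capping off all but one of its boundary circles. The embedding of $S\times D^{2n-3}$ in $\del(Y\times D^2)$ extends to $\Delta\times D^{2n-3}$. This induces a stable complex structure on $\Delta$ which extends that of $S$. Enlarge $S\times\Pi$ to $\Delta\times\Pi$ with the product structure, using handles of indices $2$ and $n+1$. By Lemma~\ref{lem:cancel}, $n$-handles attached in $\del\Delta\times\Pi$ then turn $\Delta\times\Pi$ into $\Delta\times D^{2n-2}$.

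We now have $Y\times D^2$ with $M-1$ trivial $2$-handles attached. The first Chern class vanishes on the corresponding $2$-spheres, by the choice of the structure on $\Delta$. So we can cancel these handles by stably complex $3$-handles, and we obtain $Y\times D^2$.

(c) We check that the stable complex structure of $Y$ is trivial on the factors of its summands. On $X$ this holds by construction. On $S^3$ it holds because $\pi_3(SO/U)=0$. On $S^{2n-5}$ it holds because this sphere is a fibre of $T\to S^2$. The first Chern class of $S^2$ is an even integer, and it changes by $\pm2$ when $m_1$ changes by $2$. It is determined by the formal data alone, so we choose the $m_i$ at the outset to make it zero. The structure is then trivial on $S^2$ as well.

Lemma~\ref{lem:cancel}, multiplied by an interval, now turns $Y\times D^2$ into $S^{2n-2}\times D^2$. The handles used have indices $3$, $4$, $2n-4$ and $2n-3$.

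{\bf Step 4: the homotopy class.} For each $\epsilon$ we have found a Liouville structure on $D^{2n-2}\times D^2$ with the required negative end. Relative to that end, its homotopy class is the element of $\pi_{2n-2}(SO/U)$ defined by the stable complex structure on $S^{2n-2}\times D^2$. It remains to show that one class occurs for arbitrarily small $\epsilon$. If $n$ is odd this is clear, since the group is finite.

If $n$ is even, the group is $\Z$ and is detected by the Chern character of the tangent bundle on $[S^{2n-2}]=[Y]$. The stable complex tangent bundle of $Y$ is trivial on $S\times X$, and on each copy of $Q$ it is pulled back from $T$. The two resulting trivializations over $\gamma_i\times X$ are both products of trivializations over $\gamma_i$ and over $X$. Since $\pi_{2n-4}$ of the unitary group vanishes, they differ by a map which factors through $\gamma_i$. So in reduced $K$-theory the bundle is a sum of classes pulled back from $T$ and from $S^2$. Both have dimension less than $2n-2$, and hence the Chern character vanishes on $[Y]$. The class is therefore zero for every $\epsilon$.
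\end{proof}

\end{document}
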